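\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Stationary harmonic maps from $\R^3$ into $S^2$.\\
Uniqueness of tangent maps\\ and a \L ojasiewicz inequality that allows bubbling.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $U$ be a stationary harmonic map from an open subset of $\R^3$ into the round sphere $S^2$. We make no minimality assumption, so that the blow-ups of $U$ may concentrate energy along rays.

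We first show that the distance from $8\pi\Z$ of the ratio $\rho^{-1}\int_{B_\rho}|DU|^2$ is bounded by a power, larger than $\frac12$, of the increment of this ratio between two comparable radii.

Then we deduce that, at every point, the tangent map of $U$ and the limit of the rescaled energy measures are unique, and that the tangent map is approached at least at a logarithmic rate. The same holds at infinity for entire maps with linear energy growth.
\end{abstract}

\section{Introduction}

We consider maps $U\in W^{1,2}_{\rm loc}(\Omega;S^2)$, with $\Omega\subset\R^3$ open and $S^2\subset\R^3$ the unit sphere, that are weak solutions of
\begin{equation}\label{hm}
\Delta U+|DU|^2U=0.
\end{equation}
We are interested in the solutions that are critical also for deformations of the domain.

\begin{definition}
A weak solution of (\ref{hm}) is called \emph{stationary} if
\[
\dv\big(|DU|^2\,{\rm Id}-2DU^{\top}DU\big)=0
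\]
in the sense of distributions.
\end{definition}

Smooth solutions and local minimizers of the Dirichlet integral are stationary. Suppose that $0\in\Omega$ and set
\[
\Theta(\rho)=\frac1\rho\int_{B_\rho}|DU|^2dX,\qquad U_\rho(X)=U(\rho X).
\]
The function $\Theta$ is nondecreasing. Along suitable sequences $\rho\to0$ the maps $U_\rho$ converge weakly to maps that are homogeneous of degree zero, the \emph{tangent maps}, and the measures $|DU_\rho|^2dX$ converge to \emph{tangent measures}. A basic problem of the theory is to decide whether these limits depend on the sequence.

For minimizers the convergence is strong \cite{su}, and in three dimensions the tangent maps are smooth away from the origin. Their uniqueness, for analytic targets, is a theorem of Simon \cite{simon}. See \cite{bcl}, \cite{gw} for more precise results when the target is $S^2$, and \cite{white} for a counterexample with a target which is only smooth. Simon's argument needs a sequence of blow-ups that converges smoothly away from the origin. For stationary maps strong convergence is guaranteed when the target contains no harmonic two-spheres \cite{lin}. When the target is $S^2$, what is known is that a tangent measure is the sum of the energy of a tangent map and of a measure carried by finitely many rays, along which spheres bubble off with density in $8\pi\Z$ (Lin \cite{lin}, Lin and Rivi\`ere \cite{lr}; see \cite{nv} for general targets).

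These results describe each limit, but they do not compare the limits along different sequences. Uniqueness is known for certain classes of weakly holomorphic maps \cite{cr} and, for the related abelian Higgs energy, for blow-downs of multiplicity one \cite{dhp}. As far as we know, for stationary harmonic maps the problem has remained open already for maps from $\R^3$ into $S^2$, the simplest case in which bubbling is possible. We solve it in this case. Denoting by $\Sigma$ the unit sphere of the domain, we prove

\begin{theorem}\label{main}
Let $U:\Omega\to S^2$ be a stationary harmonic map, $0\in\Omega\subset\R^3$, and let $\Theta_0=\lim_{\rho\to0}\Theta(\rho)$. Then there are a smooth harmonic map $\varphi:\Sigma\to S^2$, a nonnegative measure $\mu$ on $\Sigma$, and constants $C,\gamma>0$, with $\gamma$ depending only on $\Theta_0$, such that for small $\rho$
\begin{equation}\label{rates}
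\|U_\rho-\varphi\|_{L^2(\Sigma)}\le C|\log\rho|^{-\gamma},\qquad
|\Theta(\rho)-\Theta_0|\le C|\log\rho|^{-1-2\gamma}.
\end{equation}
Moreover, in polar coordinates $X=Rx$, $x\in\Sigma$, we have $|DU_\rho|^2dX\rightharpoonup dR\otimes\mu$ as $\rho\to0$.

If $\Omega=\R^3$ and $\Theta$ is bounded, the same statements hold for $\rho\to+\infty$, with $\Theta_0$ replaced by $\lim_{\rho\to+\infty}\Theta(\rho)$.
\end{theorem}

Thus the tangent map, the directions of the rays and their multiplicities do not depend on the sequence. The singularity need not be isolated, $\varphi$ may be constant, and the bubbles may have different orientations. We do not decide whether the rays can actually occur.

Theorem \ref{main} follows from a quantitative form of the quantization of the density proved in \cite{lr}.

\begin{theorem}\label{loj}
For each $\Lambda>0$ there are $\theta\in(0,\frac12)$ and $C>0$ such that every stationary harmonic map $U:B_1\to S^2$ with $\Theta(1)\le\Lambda$ satisfies
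\[
\dist\big(\Theta(1),8\pi\Z\big)\le C\big(\Theta(1)-\Theta(e^{-6})\big)^{\frac12+\theta}.
\]
\end{theorem}

Our point of view comes from Fusco's work \cite{fusco} on layered solutions of the vector Allen--Cahn equation. There an elliptic system is read as a second order ODE for the slices of the solution, with an \emph{effective potential} whose minimizers form noncompact families. The square of the velocity is integrable in time. The drift along the families is then controlled by two \emph{Hamiltonian identities} (see also \cite{gui}), obtained by reparametrizing the time and by translating the slices by a time dependent amount.

Here the time is $t=\log|X|$, the slices are maps from $\Sigma$ to $S^2$, and the effective potential is their Dirichlet energy $E$. Its critical points are the rational functions of $z$ or of $\bar z$, and its critical values lie in $8\pi\Z$. The first identity says that $\Theta=E-K$, where $K$ is the kinetic energy. In the second we replace the translations by vector fields on $\Sigma$ that are holomorphic outside a small disk. It then computes time averages of the Hopf differential of the slices.

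\L ojasiewicz inequalities for maps between two-spheres, valid in the presence of bubbles, are due to Topping \cite{top1}, \cite{top2} and Waldron \cite{waldron}. They involve the $L^2$ norm of the tension field, and we cannot apply them. The tension of a slice contains the acceleration, which is not controlled by $K$ uniformly in the size of the bubbles. Only a scale invariant bound is available, and it leads to the exponent $\frac12$, which is just too weak for Theorem \ref{main}. We do borrow from Topping the use of the Hopf differential as the product of the holomorphic and antiholomorphic parts of the differential, and from Waldron the idea that polynomial lower bounds for these parts improve the exponent. The selection of a slice by a maximal function comes from \cite{lin}.

We add three ingredients. First, a bubble of size $r$ persists for a time much longer than $r$, and averaging the second identity over such a time gains a power in the estimate of the Hopf differential. Second, the logarithms of the two parts of the differential, truncated at the level of the error, have bounded mean oscillation. This gives polynomial bounds on all scales at once. Third, when the slice is nearly constant away from the bubbles, its energy is computed by an integration by parts in which the leading terms cancel.

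We prove Theorem \ref{loj} in Section \ref{s2} and Theorem \ref{main} in Section \ref{s3}. Section \ref{s21} contains the Hamiltonian identities. In Section \ref{s22} we select a slice and locate its concentration scales, and in Section \ref{s23} we estimate the necks between them. In Section \ref{s24} we study the two parts of the differential, and in Section \ref{s25} their product. Section \ref{s26} puts these estimates together.

We write $|x-y|$ for the geodesic distance on $\Sigma$, $D_\rho(x)$ for a geodesic disk, and $Q_\rho(t,x)=(t-\rho,t+\rho)\times D_\rho(x)$. From now on $\nabla$, $\Delta$ and $\dv$ act on $\Sigma$, and $\avg$ denotes the mean value. The \emph{coordinate centered at $x$} is a positively oriented stereographic coordinate $z$ with $z(x)=0$ in which the metric is $(1+|z|^2/4)^{-2}|dz|^2$. In Section \ref{s2} constants depend only on $\Lambda$, unless they are called absolute. We write $f\lesssim g$ for $f\le Cg$, and $f\approx g$ for $f\lesssim g\lesssim f$.

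\section{The proof of Theorem \ref{loj}}\label{s2}

Set $u(t,x)=U(e^tx)$ and $Du=(u_t,\nabla u)$. The Dirichlet integral becomes $\iint e^t|Du|^2$, and (\ref{hm}) becomes
\begin{equation}\label{ode}
u_{tt}+u_t+\Delta u+|Du|^2u=0.
\end{equation}
We define
\[
E(t)=\int_\Sigma|\nabla u(t,\cdot)|^2,\qquad K(t)=\int_\Sigma|u_t(t,\cdot)|^2,\qquad H(t)=\Theta(e^t).
\]
We use the partial regularity theorem of Evans \cite{evans} (see also \cite{bethuel}), together with the estimates of \cite{schoen}, in the following form. The map $u$ is smooth outside a closed set of zero one-dimensional Hausdorff measure. There are absolute constants $\varepsilon_*,C_k>0$ such that, if $\rho\le1$ and $\kappa:=\rho^{-1}\int_{Q_\rho}|Du|^2\le\varepsilon_*$, then $u$ is smooth in $Q_{\rho/2}$ and
\begin{equation}\label{epsreg}
\rho^k|D^ku|\le C_k\sqrt\kappa\quad\text{in }Q_{\rho/2},\qquad k\ge1.
\end{equation}

\subsection{Hamiltonian identities}\label{s21}

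Let $S=2\nabla u\odot\nabla u-|\nabla u|^2{\rm Id}$ be the stress tensor of the slice $u(t,\cdot)$.

\begin{lemma}\label{ham}
Let $\zeta$ be a smooth function and $Y$ a smooth vector field on $\Sigma$, and let $g=g(t)$ be a test function. Then $m_\zeta(t)=\int_\Sigma\zeta(|\nabla u|^2-|u_t|^2)$ agrees a.e. with a locally absolutely continuous function, and
\begin{gather}
m_\zeta'=2\int_\Sigma\zeta|u_t|^2-2\int_\Sigma u_t\cdot\nabla_{\nabla\zeta}u,\label{H1}\\
\iint g\,\langle S,\nabla Y\rangle=\iint g\,|u_t|^2\dv Y-2\iint(g'-g)\,u_t\cdot\nabla_Yu,\label{H2}\\
\iint g\,u\times\nabla_{\nabla\zeta}u=-\iint(g'-g)\,\zeta\,u\times u_t.\label{H3}
\end{gather}
In particular $H=E-K$ and $H'=2K$ almost everywhere.
\end{lemma}

\begin{proof}
Stationarity with respect to the field $f\partial_t+Z$, with $Z$ tangent to $\Sigma$, reads
\[
\iint e^t\Big(|Du|^2(f+f_t+\dv Z)-2f_t|u_t|^2-2u_t\cdot\nabla_{\nabla f+Z_t}u-2\langle\nabla u\odot\nabla u,\nabla Z\rangle\Big)=0.
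\]
The choice $f=e^{-t}g\zeta$, $Z=0$ gives (\ref{H1}), and the choice $f=0$, $Z=e^{-t}gY$ gives (\ref{H2}). By (\ref{hm}) the field $U\times DU$ is divergence free in $\R^3$. Testing with $e^{-t}g\zeta$ gives (\ref{H3}).

For $\zeta=1$ we get $m_1'=2K$, and so $(e^tm_1)'=e^t(E+K)=(e^tH)'$. Hence $e^t(m_1-H)$ is constant. It is integrable near $-\infty$, so it vanishes.
\end{proof}

\subsection{A good slice and its concentration scales}\label{s22}

Let $U$ be as in Theorem \ref{loj} and let $\delta>0$ be any number with $\int_{-6}^0K\le\delta$. It is enough to prove that
\begin{equation}\label{goal}
\dist(\Theta(1),8\pi\Z)\lesssim\delta^{\frac12+\theta}.
\end{equation}
The left side is at most $4\pi$, so we may assume that $\delta$ is small in terms of $\Lambda$.

\begin{lemma}\label{slice}
There is a time in $(-4,-2)$, which we translate to $t=0$, such that $u$ is smooth near $\{0\}\times\Sigma$,
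\begin{equation}\label{maxK}
\int_{-\rho}^\rho K\lesssim\delta\rho\qquad\text{for }0<\rho\le2,
\end{equation}
and the function $n(x)=\sup\{\avg_Q|u_t|:\ (0,x)\in Q=Q_\rho(t,y),\ \rho\le1\}$ satisfies
\begin{equation}\label{maxn}
\int_\Sigma n^2\lesssim\delta.
\end{equation}
\end{lemma}

\begin{proof}
Almost every slice misses the singular set. By the weak $L^1$ bound for the maximal function of $K$, (\ref{maxK}) fails on a set of times of measure at most $\frac12$, if the constant is large enough. The same is true for (\ref{maxn}), by the $L^2$ bound for the uncentered maximal function of $|u_t|$ on $\R\times\Sigma$ and Chebyshev's inequality.
\end{proof}

We set
\[
v=u(0,\cdot),\qquad\tau=\Delta v+|\nabla v|^2v=-(u_{tt}+u_t+|u_t|^2u)\big|_{t=0}.
\]
From (\ref{maxK}) and $E\le\Lambda+K$ we have $K(0)\lesssim\delta$, $E(0)\le\Lambda+1$ and
\begin{equation}\label{KE}
\int_{-\rho}^\rho\big(K+\sqrt{KE}\big)\lesssim\sqrt\delta\,\rho\qquad\text{for }0<\rho\le2.
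\end{equation}
Since $|E(0)-\Theta(1)|\lesssim\delta$, we have to estimate the distance of $\int_\Sigma|\nabla v|^2$ from $8\pi\Z$.

Let $\varepsilon\le\varepsilon_*/3$ be an absolute constant, to be fixed in Lemma \ref{neck}.

\begin{lemma}\label{points}
There are points $x_0,\dots,x_N\in\Sigma$ and numbers $\lambda_0=1$, $\lambda_1,\dots,\lambda_N\in(0,1)$, with $N\le(\Lambda+1)/\varepsilon$, such that the function
\[
d(x)=\min_{0\le k\le N}\big(\lambda_k+|x-x_k|\big)
\]
satisfies $\int_{D_{d(x)/5}(x)}|\nabla v|^2\le\varepsilon$ for all $x\in\Sigma$.
\end{lemma}

\begin{proof}
The function $\varrho(x)=\sup\{\rho\le1:\int_{D_\rho(x)}|\nabla v|^2\le\varepsilon\}$ is positive and $1$-Lipschitz. Choose $x_0$ arbitrarily. For $k\ge1$ let $x_k$ minimize $\varrho$ among the points $x$ such that $\varrho(x)<1$ and $D_{\varrho(x)}(x)$ is disjoint from $D_{\lambda_l}(x_l)$ for $1\le l<k$, and set $\lambda_k=\varrho(x_k)$. Each chosen disk carries energy $\varepsilon$, so the process stops after at most $(\Lambda+1)/\varepsilon$ steps.

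If $\varrho(x)<1$, the first chosen disk that meets $D_{\varrho(x)}(x)$ has $\lambda_k\le\varrho(x)$, and so $d(x)\le3\varrho(x)$. If $\varrho(x)=1$ we use $d\le1+\pi<5$.
\end{proof}

We define the local scale $r(x)=d(x)/200$. It is $\frac1{200}$-Lipschitz and smaller than $\frac1{40}$. The next lemma shows that the structure of $v$ at scale $r$ persists for a time much longer than $r$.

\begin{lemma}\label{persist}
Let $x\in\Sigma$, $r=r(x)$ and $1\le M\le\min\{\delta^{-1/4},1/r\}$. Then $u$ is smooth in $[-Mr,Mr]\times D_{2r}(x)$ and, with $C_*$ absolute,
\begin{gather}
r|\nabla v|\le C_*\sqrt\varepsilon\quad\text{in }D_{2r}(x),\label{P1}\\
\sup_{Q_{2r}(0,x)}\big(|u_t|+r|Du_t|\big)+\sup_{D_{2r}(x)}r|\tau|\lesssim\inf_{D_{2r}(x)}n\lesssim\frac{\sqrt\delta}r,\label{P2}\\
r|\nabla u(t,\cdot)-\nabla v|\lesssim M\sqrt\delta\quad\text{in }D_{2r}(x),\text{ for }|t|\le Mr.\label{P3}
\end{gather}
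\end{lemma}

\begin{proof}
Let $0\le\zeta\le1$ be equal to $1$ in $D_{16r}(x)$ and supported in $D_{32r}(x)$, with $|\nabla\zeta|\lesssim1/r$. Then $m_\zeta(0)\le\varepsilon$. From (\ref{H1}) and (\ref{KE}),
\[
\int_\Sigma\zeta|\nabla u(t,\cdot)|^2\le\varepsilon+K(t)+CM\sqrt\delta\qquad\text{for a.e. }|t|\le(M+8)r.
\]
This and (\ref{maxK}) give, for $|t|\le Mr$ and small $\delta$,
\[
\frac1{8r}\int_{Q_{8r}(t,x)}|Du|^2\le2\varepsilon+CM\sqrt\delta\le3\varepsilon.
\]
Hence (\ref{epsreg}) holds in $Q_{4r}(t,x)$, and (\ref{P1}) follows.

Differentiating (\ref{ode}) in $t$ we get a linear elliptic system for $u_t$, whose coefficients and their derivatives are bounded at scale $r$. Interior estimates yield
\begin{equation}\label{lin}
\sup_{Q_{2r}(t,x)}\big(|u_t|+r|Du_t|\big)\lesssim\avg_{Q_{4r}(t,x)}|u_t|.
\end{equation}
For $t=0$ this gives (\ref{P2}), by the definition of $n$, the expression of $\tau$, and (\ref{maxn}). Finally we cover $[-Mr,Mr]$ by intervals of length $r$ and sum (\ref{lin}). In $D_{2r}(x)$ we obtain
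\[
\int_{-Mr}^{Mr}|\nabla u_t|\,dt\lesssim\frac1{r^3}\int_{-(M+4)r}^{(M+4)r}\int_{D_{4r}(x)}|u_t|\lesssim\frac1{r^2}\int_{-(M+4)r}^{(M+4)r}\sqrt K\lesssim\frac{M\sqrt\delta}r,
\]
which proves (\ref{P3}).
\end{proof}

In particular
\begin{equation}\label{tension}
r^2|\tau|\lesssim\sqrt\delta\quad\text{on }\Sigma,\qquad\int_\Sigma r^2|\tau|^2\lesssim\delta.
\end{equation}

\subsection{The necks}\label{s23}

Let $\cS$ be the set formed by the numbers $\lambda_k$ and by the nonzero distances $|x_k-x_l|$. It contains $1$ and has at most $(N+1)^2$ elements. We set
\[
\ell(x)=\dist\big(\log d(x),\log\cS\big).
\]
We say that $\rho\in(0,1)$ is \emph{free for} $x_k$ if $\lambda_k<\rho$ and $[\rho/8,8\rho]\cap\cS=\emptyset$. In that case each $x_l$ is at distance less than $\rho/8$ or more than $8\rho$ from $x_k$, and therefore
\begin{equation}\label{free}
\rho/4\le d\le5\rho\quad\text{in }D_{4\rho}(x_k)\setminus D_{\rho/2}(x_k).
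\end{equation}
We denote by $\nu$ the outer unit normal of a disk.

\begin{lemma}\label{flux}
If $\rho$ is free for $x_k$ and $\mathcal A=D_{2\rho}(x_k)\setminus D_\rho(x_k)$, then
\[
\Big|\int_{\partial D_\rho(x_k)}v\times v_\nu\Big|\lesssim\|n\|_{L^2(\mathcal A)}\lesssim\sqrt\delta.
\]
\end{lemma}

\begin{proof}
We use (\ref{H3}). Take $\zeta=1$ in $D_\rho(x_k)$, supported in $D_{2\rho}(x_k)$, with $|\nabla\zeta|\lesssim1/\rho$. Take $g\ge0$ supported in $|t|\le\rho/800$, with $\int g=1$ and $|g'|\lesssim\rho^{-2}$. The right side of (\ref{H3}) is bounded by
\[
C\rho^{-2}\int_{Q_{2\rho}(0,x_k)}|u_t|\lesssim\rho\inf_{\mathcal A}n\lesssim\|n\|_{L^2(\mathcal A)}.
\]
By (\ref{free}) and (\ref{P2}) we have $|u\times\nabla u-v\times\nabla v|\lesssim n$ in $\mathcal A$ for $t$ in the support of $g$. It follows that $|\int_{\mathcal A}v\times\nabla_{\nabla\zeta}v|\lesssim\|n\|_{L^2(\mathcal A)}$. We conclude by integrating by parts in $\mathcal A$, since $\dv(v\times\nabla v)=v\times\tau$ and $|\tau|\lesssim n/\rho$.
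\end{proof}

The decay argument below is of a kind familiar from the analysis of necks in two dimensions, see \cite{qt}. Lemma \ref{flux} takes the place of the Pohozaev identity.

\begin{lemma}\label{neck}
If the absolute constant $\varepsilon$ is small enough, there is $C_0\ge1$ such that, with $L=C_0\log(1/\delta)$,
\[
r|\nabla v|\lesssim\sqrt\delta\quad\text{on }\{\ell\ge L-1\},\qquad\int_{\{\ell\ge L-1\}}|\nabla v|^2\lesssim\delta.
\]
\end{lemma}

\begin{proof}
1. Let $V$ be a $C^1$ vector field on the flat cylinder $[-T,T]\times S^1$, $T\ge2$, with coordinates $(s,\vartheta)$. Then
\begin{equation}\label{cyl}
\sup_{s=0}|V|\le C_1e^{-T}\sup|V|+C_T\Big(\sup|\dv V|+\sup|\curl V|+\big|\avg_{s=0}V\big|\Big),
\end{equation}
where $C_1$ is absolute and $C_T$ depends only on $T$. Indeed, if we subtract from $V_s-iV_\vartheta$ a Cauchy transform of its $\bar\partial$ derivative, we get a holomorphic function. Its nonconstant Fourier modes at $s=0$ are bounded by $Ce^{-T}$ times its supremum. We fix $T$ so that $C_1e^{-T}$ is a small absolute constant.

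2. Let $\ell(x)\ge10$ and let $k$ realize the minimum in the definition of $d(x)$. Then $d(x)\le e^{-\ell(x)}$ and $\lambda_k\le e^{-\ell(x)}d(x)$, so that $d(x)/2\le|x-x_k|\le d(x)$. Let $z=e^{s+i\vartheta}$ be the coordinate centered at $x_k$, and let $s_x=\log|z(x)|$. For $|s-s_x|\le\ell(x)-5$ the circle $|z|=e^s$ has a radius which is free for $x_k$. For these $s$ set
\[
\omega(s)=\max_{|z|=e^s}\big(|v_s|^2+|v_\vartheta|^2\big)^{\frac12},\qquad
n_k(s;h)^2=\int_{\{|\log|z|-s|\le h\}}n^2 .
\]
By (\ref{free}) and (\ref{P1}), $\omega$ is bounded by an absolute multiple of $\sqrt\varepsilon$.

We apply (\ref{cyl}), centered at $s$, to the three components of $V=(v\times v_s,v\times v_\vartheta)$. Its curl is $2v_s\times v_\vartheta$, and so is at most $\omega^2$. The mean of $v\times v_\vartheta$ on a circle is at most $\pi\omega^2$, because we may subtract a constant from the first factor. The divergence and the mean of $v\times v_s$ are bounded by $Cn_k(s;T+2)$, by (\ref{P2}) and Lemma \ref{flux}. We can therefore fix $\varepsilon$, depending only on $T$, in such a way that
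\[
\omega(s)\le\frac14\max_{|s'-s|\le T}\omega(s')+Cn_k(s;T+2)\qquad\text{for }|s-s_x|\le\ell(x)-5-T.
\]

3. Iterating, we find an absolute $c>0$ such that
\[
r(x)|\nabla v(x)|\lesssim e^{-c\ell(x)}+\tilde n_k(s_x),\qquad\tilde n_k(s)^2:=\sum_{j\ge1}4^{-j}n_k(s;jT+2)^2.
\]
From (\ref{maxn}) we have $\tilde n_k^2\lesssim\delta$ and $\int_\R\tilde n_k^2\,ds\lesssim\delta$. We take $C_0=\max\{1,1/c\}$, and the first statement follows. For the second we square and integrate in $ds\,d\vartheta$, for each $k$, using $r(x)\approx e^{s_x}$ and $|\ell(x)-\dist(s_x,\log\cS)|\le1$.
\end{proof}

\subsection{The decomposition of the differential}\label{s24}

Let $v_1,v_2$ be the derivatives of $v$ along a positively oriented orthonormal frame. The norms of the holomorphic and antiholomorphic parts of the differential are
\[
a_\pm=\tfrac12|v_1\mp v\times v_2|.
\]
They do not depend on the frame, and replacing $v$ by $-v$ exchanges them. Let $\Jac v=v\cdot(v_1\times v_2)$, and let $\Phi=4\,v_z\cdot v_z\,dz^2$ be the Hopf differential. Then
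\begin{equation}\label{algebra}
|\nabla v|^2=2(a_+^2+a_-^2)=\pm2\Jac v+4a_\mp^2,\qquad|\Phi|=4a_+a_-,
\end{equation}
where $|\Phi|$ is computed in the round metric.

The function $a_+$ is the norm of a section $\partial v$ of the Hermitian line bundle $T^{*1,0}\Sigma\otimes v^*TS^2$. The natural connection $\mathsf D$ of this bundle satisfies
\begin{equation}\label{CR}
|{\rm curvature}|\lesssim1+|\nabla v|^2,\qquad|\mathsf D^{0,1}\partial v|\lesssim|\tau|.
\end{equation}

\begin{lemma}\label{bmo}
Let $\alpha$ be a smooth section of a Hermitian line bundle over $\Sigma$, with a unitary connection $\mathsf D$ of curvature $F$. Suppose that $\int|F|+\int|\mathsf D^{0,1}\alpha|^2\le\Lambda'$. Then $h=\log(1+|\alpha|^2)$ satisfies $\|h\|_{BMO(\Sigma)}\le C(\Lambda')$.
\end{lemma}

\begin{proof}
Consider the globally defined one-form $\xi={\rm Im}(\bar\alpha\,\mathsf D\alpha)/(1+|\alpha|^2)$. In a positive orthonormal frame write $\psi=\mathsf D_1\alpha+i\mathsf D_2\alpha$ and $[\mathsf D_1,\mathsf D_2]=-iF$. We have
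\[
{\rm Re}(\bar\alpha\mathsf D_1\alpha)={\rm Im}(\bar\alpha\mathsf D_2\alpha)+{\rm Re}(\bar\alpha\psi),\qquad
{\rm Re}(\bar\alpha\mathsf D_2\alpha)=-{\rm Im}(\bar\alpha\mathsf D_1\alpha)+{\rm Im}(\bar\alpha\psi).
\]
Hence $\frac12dh=-*\xi+W$ with $|W|\le|\psi|$, and
\[
\tfrac12\Delta h=*d\xi+\dv W.
\]
Since $2\,{\rm Im}(\overline{\mathsf D_1\alpha}\,\mathsf D_2\alpha)=|\mathsf D\alpha|^2-|\psi|^2$, a direct computation gives
\[
*d\xi=\frac{|\mathsf D\alpha|^2-|\psi|^2}{(1+|\alpha|^2)^2}-\frac{F|\alpha|^2}{1+|\alpha|^2}\ge-|\psi|^2-|F|.
\]
As $\int_\Sigma d\xi=0$, we get $\|d\xi\|_{L^1}\le C\Lambda'$. So $h$ is the sum of the Green potential of a function bounded in $L^1$ and of a function whose gradient is bounded in $L^2$. In two dimensions both are bounded in $BMO$.
\end{proof}

We measure the two parts of the differential at the local scale by the \emph{amplitudes}
\[
A_\pm(x)=\exp\Big(\avg_{D_{r(x)}(x)}h_\pm\Big),\qquad h_\pm=\log\big(\sqrt\delta+r\,a_\pm\big),
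\]
and we set $A_\pm^0=\exp(\avg_\Sigma h_\pm)$. By (\ref{P1}), $A_\pm\lesssim1$.

\begin{lemma}\label{ampl}
The amplitudes have the following properties.
\begin{enumerate}
\item $\sqrt\delta+r\,a_\pm\lesssim A_\pm(x)$ in the closure of $D_{r(x)}(x)$.
\item If $r(x),r(y)\in[\rho/1000,10\rho]$ and $|x-y|\le10\rho$ for some $\rho>0$, then $A_\pm(x)\approx A_\pm(y)$.
\item There is $p=p(\Lambda)\ge1$ such that $|\log(A_\pm(x)/A^0_\pm)|\le\frac p2\big(1+\log(1/r(x))\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to consider the sign $+$. We first show that $\|h_+\|_{BMO}\lesssim1$. Set
\[
q_k(x)=\lambda_k^2+2-2x\cdot x_k,\qquad\hat r=\Big(\sum_{k=0}^N\frac1{q_k}\Big)^{-\frac12}\approx r.
\]
With $c=x\cdot x_k$ one finds $\Delta\log q_k=4(c\lambda_k^2-(1-c)^2)/q_k^2\ge-2$. A lower bound for the Laplacian of the logarithm is preserved under sums of positive functions. Therefore
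\[
2\log\hat r=\log\prod_kq_k-\log\sum_k\prod_{l\ne k}q_l
\]
is the difference of two functions whose Laplacians are bounded below by $-2(N+1)$ and have zero integral. It follows that $\int_\Sigma|\Delta\log\hat r|\lesssim1$.

The unitary connection $\hat{\mathsf D}=\mathsf D+i*d\log\hat r$ satisfies $\hat{\mathsf D}^{0,1}(\hat r\,\partial v)=\hat r\,\mathsf D^{0,1}\partial v$, and its curvature differs from that of $\mathsf D$ by $\Delta\log\hat r$, up to the sign. By (\ref{CR}) and (\ref{tension}), Lemma \ref{bmo} applies to $\hat{\mathsf D}$ and $\alpha=\hat r\,\partial v/\sqrt\delta$. Since $h_+-\frac12\log(1+|\alpha|^2)-\frac12\log\delta$ is bounded, the claim follows. Statements 2 and 3 are now the usual comparisons between averages of a $BMO$ function.

To prove 1, fix $x$ and let $r=r(x)$. In $D_{2r}(x)$ the curvature of $\mathsf D$ is $O(r^{-2})$, so in the radial gauge the connection form is $O(r^{-1})$. In this gauge $\partial v$ is a complex function $\beta$ and, by (\ref{CR}) and (\ref{tension}),
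\[
\beta_{\bar z}=b\beta+b_0,\qquad|b|\lesssim r^{-1},\qquad|b_0|\lesssim\sqrt\delta\,r^{-2}.
\]
Let $G$ be the Cauchy transform of $b$, which is bounded. Subtracting from $e^{-G}\beta$ the Cauchy transform of $e^{-G}b_0$, we get $e^{-G}\beta=f+O(\sqrt\delta/r)$ with $f$ holomorphic. Hence $h_+$ differs by a bounded function from $\log(\sqrt\delta+r|f|)$, which is subharmonic. For $|y-x|\le r$ we conclude that
\[
h_+(y)\le C+\avg_{D_r(y)}h_+\le C+\avg_{D_r(x)}h_+ .\qedhere
\]
\end{proof}

\subsection{An estimate for the Hopf differential}\label{s25}

Here we use the second Hamiltonian identity. With $M=1$ the next lemma gives a bound of order $\sqrt\delta$. The improvement of the exponent in Theorem \ref{loj} comes from the possibility of taking $M$ large.

\begin{lemma}\label{hopf}
Let $x$, $r$ and $M$ be as in Lemma \ref{persist}. Then
\[
r^2|\Phi(x)|\lesssim\frac{\sqrt\delta}M+M\sqrt\delta\,\big(A_+(x)+A_-(x)\big)+M^2\delta.
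\]
\end{lemma}

\begin{proof}
Let $z$ be the coordinate centered at $x$ and let $\phi(t,z)=4u_z\cdot u_z$. Let $\chi\ge0$ be a radial function supported in $|z|<r/2$, with $\int\chi=1$, $\chi\lesssim r^{-2}$ and $|\nabla\chi|\lesssim r^{-3}$. Integrals containing $\chi$ are taken with respect to the Lebesgue measure of the $z$ plane.

Given a complex number $c$ with $|c|=1$, let $Y$ be the vector field whose complex component is the convolution $c\,\chi*\frac1{\pi z}$. Then $Y_{\bar z}=c\chi$, and $Y=c/(\pi z)$ for $|z|>r/2$. So $Y$ extends smoothly to $\Sigma$ and, in the round metric, $|Y|\lesssim r^{-1}$ and $|\dv Y|\lesssim r^{-2}$. Since $S$ is trace free,
\[
\int_\Sigma\langle S,\nabla Y\rangle=2\,{\rm Re}\int\phi\,Y_{\bar z}=2\,{\rm Re}\Big(c\int\phi\chi\Big).
\]
We insert $Y$ in (\ref{H2}), with $g\ge0$ supported in $(-Mr,Mr)$, $\int g=1$ and $|g'|\lesssim(Mr)^{-2}$. Recalling that $Mr\le1$ and that $c$ is arbitrary, from (\ref{maxK}) and (\ref{KE}) we get
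\begin{equation}\label{average}
r^2\Big|\iint g\,\phi\,\chi\Big|\lesssim\delta+\frac{\sqrt\delta}M.
\end{equation}

Write $A=A_+(x)+A_-(x)$. By Lemma \ref{ampl}, $r|\nabla v|\lesssim A$ on the support of $\chi$. Thus (\ref{P3}) gives there
\[
r^2|\phi(t,\cdot)-\phi(0,\cdot)|\lesssim M\sqrt\delta\,A+M^2\delta\qquad\text{for }|t|\le Mr.
\]
Moreover $|\phi_{\bar z}(0,\cdot)|\lesssim|\nabla v||\tau|\lesssim A\sqrt\delta\,r^{-3}$. Since $\chi$ is radial, the Cauchy formula gives
\[
r^2\Big|\phi(0,0)-\int\phi(0,\cdot)\chi\Big|\lesssim A\sqrt\delta.
\]
These two estimates and (\ref{average}) prove the lemma.
\end{proof}

We now fix
\[
\sigma=\frac1{100p},\qquad\eta=\delta^{\frac14+\frac\sigma2}.
\]

\begin{lemma}\label{product}
We have $A_+A_-\lesssim\sqrt\delta$ on $\Sigma$. At the points where $r\le\delta^\sigma$ we have also
\begin{equation}\label{gain}
A_+A_-\lesssim\delta^{\frac12+\sigma}+\delta^{\frac12-\sigma}(A_++A_-),\qquad\min\{A_+,A_-\}\lesssim\eta.
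\end{equation}
\end{lemma}

\begin{proof}
By the definition of the amplitudes and (\ref{algebra}),
\[
A_+(x)A_-(x)\le\sup_{D_{r(x)}(x)}\Big(\tfrac14r^2|\Phi|+\sqrt\delta\,r(a_++a_-)+\delta\Big).
\]
We apply Lemma \ref{hopf} at the points of $D_{r(x)}(x)$, and we use statements 1 and 2 of Lemma \ref{ampl}. The choice $M=1$ gives the first bound. If $r(x)\le\delta^\sigma$ we may take $M=\delta^{-\sigma}/2$, which gives the first inequality in (\ref{gain}). This in turn implies $\min\{A_+,A_-\}\lesssim\eta+\delta^{\frac12-\sigma}\lesssim\eta$.
\end{proof}

\subsection{Completing the proof of Theorem \ref{loj}}\label{s26}

The integers come from the following elementary fact.

\begin{lemma}\label{degree}
Let $G\subset\Sigma$ be bounded by finitely many circular arcs and let $w:\overline G\to S^2$ be continuous and piecewise smooth. Then
\[
\dist\Big(\int_G\Jac w,\,4\pi\Z\Big)\le C\Big(\int_{\partial G}|\partial_ew|\Big)^2,
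\]
where $e$ is the unit tangent to $\partial G$ and $C$ is absolute.
\end{lemma}

\begin{proof}
The function $f(y)=\deg(w,G,y)$ on $S^2$ takes integer values and has integral $\int_G\Jac w$. By Stokes' theorem its total variation is at most $\int_{\partial G}|\partial_ew|$. If $m\in\Z$ is a median of $f$, the Sobolev--Poincar\'e inequality gives $\int|f-m|\le\int|f-m|^2\le C|Df|(S^2)^2$.
\end{proof}

We now prove (\ref{goal}).

\medskip\noindent
1. \emph{A covering.} Choose a maximal family of points $y_i$ such that the disks $D_{r(y_i)/4}(y_i)$ are disjoint. Then the disks $W_i=D_{r(y_i)}(y_i)$ cover $\Sigma$. For each $\rho$, the points with $\rho\le d\le2\rho$ lie in $\bigcup_kD_{2\rho}(x_k)$, so at most $C$ of them are among the $y_i$. We call $W_i$ \emph{essential} if $\ell(y_i)\le L$. There are at most $CL$ essential disks. Since $1\in\cS$, every disk with $d(y_i)\ge\delta$ is essential. The other disks lie in the set $\{\ell\ge L-1\}$ of Lemma \ref{neck}.

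\medskip\noindent
2. \emph{Two cases.} Let $\cT=\{r\ge\delta^{2\sigma}/1000\}$. By statement 3 of Lemma \ref{ampl} and the choice of $\sigma$,
\[
\delta^{0.01}A^0_\pm\lesssim A_\pm\lesssim\delta^{-0.01}A^0_\pm\quad\text{on }\cT.
\]

\noindent a) Suppose that $\min\{A_+^0,A_-^0\}\le\delta^{0.27}$. Then $\min\{A_+,A_-\}\lesssim\delta^{0.26}\le\eta$ on $\cT$. By (\ref{gain}), $\min\{A_+,A_-\}\lesssim\eta$ on the whole of $\Sigma$. In this case we set $\cD=\Sigma$.

\noindent b) Otherwise $A_\pm\gtrsim\delta^{0.28}$ on $\cT$, and the bound $A_+A_-\lesssim\sqrt\delta$ gives
\begin{equation}\label{flat}
A_++A_-\lesssim\omega_0:=\delta^{0.22}\quad\text{on }\cT.
\end{equation}
As $\delta$ is small, there is $R\in[\delta^{2\sigma},\delta^\sigma]$ with $[R/100,100R]\cap\cS=\emptyset$. Among the points $x_k$ with $\lambda_k<R$, being at distance less than $R$ is an equivalence relation. We choose a representative in each class. We denote by $\cD_l$ the disks of radius $R$ centered at the representatives, and we set $\Gamma_l=\partial\cD_l$ and $\cD=\bigcup_l\cD_l$ (possibly empty).

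The centers are more than $100R$ apart, and $R$ is free for each of them. We have $d\ge R/2$ outside $\cD$ and $d\le2R$ in $\overline\cD$. Therefore the disks $\overline{W_i}$ that meet $\Sigma\setminus\cD$ are essential and lie in $\cT$, while those that meet $\overline\cD$ satisfy $r(y_i)\le\delta^\sigma$.

In both cases
\begin{equation}\label{dich}
\min\{A_+(y_i),A_-(y_i)\}\lesssim\eta\qquad\text{whenever }\overline{W_i}\text{ meets }\overline\cD.
\end{equation}

\medskip\noindent
3. \emph{Orientation.} To each essential disk whose closure meets $\overline\cD$ we give a sign $s_i$ such that
\[
A_{-s_i}(y_i)\lesssim\min\{A_+(y_i),A_-(y_i)\}.
\]
In case b) we do this in such a way that all the disks whose closure meets $\Gamma_l$ get the same sign, denoted by $\varsigma_l$. This is possible by statement 2 of Lemma \ref{ampl}. From (\ref{dich}) and statement 1 of the same lemma,
\begin{equation}\label{oriented}
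r\,a_{-s_i}\lesssim\eta\quad\text{in }\overline{W_i}.
\end{equation}
We make these disks disjoint, by removing from each one the preceding ones, and we intersect them with $\cD$. Let $G_\pm$ be the union of the resulting cells of sign $\pm$. The rest of $\cD$ is covered by nonessential disks. Hence (\ref{algebra}), (\ref{oriented}) and Lemma \ref{neck} give
\begin{equation}\label{inner}
\int_\cD|\nabla v|^2=2\int_{G_+}\Jac v-2\int_{G_-}\Jac v+O(\eta^2L).
\end{equation}
Up to finitely many points, a point of $\partial G_\pm$ that is not on a circle $\Gamma_l$ lies either in the closures of two cells of opposite signs, or in a nonessential disk. In the first situation $r|\nabla v|\lesssim\eta$ by (\ref{oriented}), and in the second $r|\nabla v|\lesssim\sqrt\delta\le\eta$ by Lemma \ref{neck}. These points lie on the boundaries of at most $CL$ disks, so
\begin{equation}\label{length}
\int_{\partial G_\pm\setminus\bigcup_l\Gamma_l}|\nabla v|\lesssim\eta L.
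\end{equation}
In case a), Lemma \ref{degree}, (\ref{inner}) and (\ref{length}) yield
\begin{equation}\label{final}
\dist\Big(\int_\Sigma|\nabla v|^2,\,8\pi\Z\Big)\lesssim\eta^2L^2.
\end{equation}
In steps 4 and 5 we prove (\ref{final}) in case b).

\medskip\noindent
4. \emph{The energy inside $\cD$.} Let $P_l$ be a value of $v$ on $\Gamma_l$. By (\ref{flat}), $|v-P_l|+R|\nabla v|\lesssim\omega_0$ on the annulus $\mathcal C_l$ concentric with $\cD_l$, of radii $R$ and $2R$. Define $w=v$ in $\cD$. In $\mathcal C_l$ let $w$ be the projection on $S^2$ of a radial interpolation between $v$, on $\Gamma_l$, and the constant $P_l$, on the outer circle. On $S^2\setminus\{-P_l\}$ the area form is the differential of
\[
\alpha_l=\frac{P_l\cdot(y\times dy)}{1+P_l\cdot y}.
\]
Thus $\int_{\mathcal C_l}\Jac w=-\int_{\Gamma_l}v^*\alpha_l$, where $\Gamma_l$ is oriented by the unit tangent $e$ for which $(\nu,e)$ is a positive frame. Moreover
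\[
2\int_{\Gamma_l}v^*\alpha_l=-\int_{\Gamma_l}(v-P_l)\cdot(v\times v_e)+O(\omega_0^3).
\]
We add $\mathcal C_l$ to the set $G_{\varsigma_l}$. This removes $\Gamma_l$ from its boundary and adds a circle on which $w$ is constant. We apply Lemma \ref{degree} to $w$ on the two enlarged sets. With (\ref{inner}) and (\ref{length}) we obtain, for some $m\in\Z$,
\begin{equation}\label{inside}
\int_\cD|\nabla v|^2=8\pi m-\sum_l\varsigma_l\int_{\Gamma_l}(v-P_l)\cdot(v\times v_e)+O(\eta^2L^2+\omega_0^3).
\end{equation}

\medskip\noindent
5. \emph{The energy outside $\cD$.} The set $\Sigma\setminus\cD$ is connected, and it is covered by at most $CL$ disks $W_i$ contained in $\cT$. If $P$ is a value of $v$ on this set, (\ref{flat}) gives $|v-P|\lesssim\omega_0L$ there. Since $\Delta v=\tau-|\nabla v|^2v$, from (\ref{tension}) and (\ref{flat}) we have
\[
\int_{\Sigma\setminus\cD}|\Delta v|\lesssim(\sqrt\delta+\omega_0^2)L\lesssim\omega_0^2L.
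\]
From $v_\nu=(v\times v_\nu)\times v$ and Lemma \ref{flux} we have
\[
\Big|\int_{\Gamma_l}v_\nu\Big|\lesssim\sqrt\delta+\omega_0^2\lesssim\omega_0^2.
\]
We integrate by parts against $v-P$, and we use the last estimate to replace $P$ by $P_l$ on $\Gamma_l$. This gives
\[
\int_{\Sigma\setminus\cD}|\nabla v|^2=-\sum_l\int_{\Gamma_l}(v-P_l)\cdot v_\nu+O(\omega_0^3L^2).
\]
Adding (\ref{inside}), we get
\[
\int_\Sigma|\nabla v|^2=8\pi m-\sum_l\int_{\Gamma_l}(v-P_l)\cdot(v_\nu+\varsigma_l\,v\times v_e)+O\big((\eta^2+\omega_0^3)L^2\big).
\]
Now $|v_\nu+\varsigma_l\,v\times v_e|=2a_{-\varsigma_l}$. Let $A_\pm$ be evaluated at any point of $\Gamma_l$. By Lemma \ref{ampl} and the choice of $\varsigma_l$, on $\Gamma_l$ we have
\[
|v-P_l|\lesssim\max\{A_+,A_-\},\qquad R\,a_{-\varsigma_l}\lesssim\min\{A_+,A_-\}.
\]
So the integral over $\Gamma_l$ is bounded by $CA_+A_-$. By (\ref{gain}) and (\ref{flat}),
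\[
A_+A_-\lesssim\delta^{\frac12+\sigma}+\delta^{\frac12-\sigma}\omega_0\lesssim\eta^2.
\]
There are at most $N$ circles, and $\omega_0^3=\delta^{0.66}\le\eta^2$. This proves (\ref{final}) in case b).

\medskip\noindent
6. Since $\eta^2L^2=C_0^2\,\delta^{\frac12+\sigma}\log^2(1/\delta)$, (\ref{final}) implies (\ref{goal}) with $\theta=\sigma/2$. Theorem \ref{loj} is proved. \qed

\section{The proof of Theorem \ref{main}}\label{s3}

We return to the original variable $t=\log|X|$, and constants may now depend on $U$. We consider the limit $t\to-\infty$. Let $\theta$ be given by Theorem \ref{loj} for $\Lambda=\Theta_0+1$.

\medskip\noindent
1. \emph{Decay of the energy ratio.} Applying Theorem \ref{loj} to $U_{e^t}$ we get, for large $-t$,
\begin{equation}\label{lojt}
\dist(H(t),8\pi\Z)\le C\big(H(t)-H(t-6)\big)^{\frac12+\theta}.
\end{equation}
The right side tends to zero, so $\Theta_0\in8\pi\Z$. For large $-t$ the left side is therefore $h(t):=H(t)-\Theta_0\ge0$.

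Fix $T$ with $-T$ large, and set $h_k=h(T-6k)$ and $\kappa=2/(1+2\theta)\in(1,2)$. Then
\begin{equation}\label{discrete}
h_k^\kappa\le C(h_k-h_{k+1}).
\end{equation}
As long as $h_{k+1}>0$, it follows that
\[
h_{k+1}^{1-\kappa}-h_k^{1-\kappa}\ge(\kappa-1)h_k^{-\kappa}(h_k-h_{k+1})\ge\frac{\kappa-1}C.
\]
Hence $h_k\le Ck^{-1/(\kappa-1)}$. Since $h$ is monotone,
\[
h(t)\le C|t|^{-1-2\gamma},\qquad\gamma=\frac{2\theta}{1-2\theta}.
\]
This is the second estimate in (\ref{rates}).

\medskip\noindent
2. \emph{Convergence of the slices.} From $H'=2K$ we get $\int_{2t}^t\sqrt K\le(|t|\,h(t))^{1/2}\le C|t|^{-\gamma}$. Summing over dyadic intervals,
\begin{equation}\label{finite}
\int_{-\infty}^t\sqrt K\le C|t|^{-\gamma}.
\end{equation}
So the curve $t\mapsto u(t,\cdot)$ has finite length in $L^2(\Sigma)$ near $-\infty$. It converges to a map $\varphi$, with the rate stated in (\ref{rates}).

It follows that $U_\rho$ converges to $\varphi(X/|X|)$ strongly in $L^2_{\rm loc}$ and weakly in $W^{1,2}_{\rm loc}$. The condition that $U_\rho\times DU_\rho$ is divergence free passes to the limit. Thus $\varphi\in W^{1,2}(\Sigma;S^2)$ is weakly harmonic, and it is smooth by H\'elein's theorem \cite{helein}.

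\medskip\noindent
3. \emph{Convergence of the energy.} Let $\zeta$ be a smooth function on $\Sigma$. From (\ref{H1}) and $E=H+K$ we have $|m_\zeta'|\le C\|\zeta\|_{C^1}(K+\sqrt K)$, which is integrable near $-\infty$ by (\ref{finite}). Hence $m_\zeta(t)$ has a limit $\mu(\zeta)$. Since $\int_{t-1}^tK\to0$,
\[
\mu(\zeta)=\lim_{t\to-\infty}\int_{t-1}^t\int_\Sigma\zeta|\nabla u|^2,
\]
and so $\mu$ is a nonnegative measure of mass $\Theta_0$. For every continuous $\chi$ with compact support in $\R$,
\[
\int\chi(\log|X|)\,\zeta\Big(\frac X{|X|}\Big)|DU_\rho|^2dX=\int e^t\chi(t)\,m_\zeta(t+\log\rho)\,dt+o(1)\longrightarrow\mu(\zeta)\int e^t\chi(t)\,dt.
\]
No mass concentrates at the origin, because $\int_{B_R}|DU_\rho|^2=R\,\Theta(\rho R)$. This proves $|DU_\rho|^2dX\rightharpoonup dR\otimes\mu$.

\medskip\noindent
4. \emph{The limit at infinity.} If $\Omega=\R^3$ and $\Theta$ is bounded, (\ref{lojt}) holds for every $t$, with $\Lambda=\sup\Theta$. It also holds with $H(t-6)$ in place of $H(t)$ on the left side, after changing $C$. Therefore $\sup\Theta\in8\pi\Z$, and the numbers $h_k=\sup\Theta-H(T+6k)$ satisfy (\ref{discrete}) for large $T$. The rest of the argument is unchanged. \qed

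\end{document}
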